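\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\Ql}{{\ol{\mathbb Q}_\ell}}
\nc{\BA}{\mathbb A}\nc{\BD}{\mathbb D}\nc{\BF}{\mathbb F}\nc{\BP}{\mathbb P}
\nc{\BR}{\mathbb R}\nc{\BZ}{\mathbb Z}\nc{\Gm}{{\mathbb G_m}}
\nc{\CA}{\mathcal A}\nc{\CB}{\mathcal B}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}\nc{\CJ}{\mathcal J}\nc{\CK}{\mathcal K}\nc{\CP}{\mathcal P}
\nc{\fa}{\mathfrak a}\nc{\fg}{\mathfrak g}\nc{\fm}{\mathfrak m}\nc{\fr}{\mathfrak r}
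\nc{\sA}{\mathsf A}\nc{\sB}{\mathsf B}\nc{\sfp}{\mathsf p}\nc{\sfq}{\mathsf q}
\nc{\sfn}{\mathsf n}\nc{\sff}{\mathsf f}
\nc{\Shv}{\on{Shv}}\nc{\Ch}{\on{Ch}}\nc{\Ind}{\on{Ind}}\nc{\DL}{\on{DL}}
\nc{\Ad}{\on{Ad}}\nc{\Tr}{\on{Tr}}\nc{\Rep}{\on{Rep}}\nc{\Ext}{\on{Ext}}
\nc{\Id}{\on{Id}}\nc{\id}{\on{id}}\nc{\ch}{\on{ch}}\nc{\pr}{\on{pr}}
\nc{\Rad}{\on{Rad}}\nc{\Vect}{\on{Vect}}\nc{\diag}{\on{diag}}
\nc{\DGCat}{\on{DGCat}}\nc{\AGCat}{\on{AGCat}}\nc{\CHom}{\mathcal Hom}
\nc{\reg}{{\on{reg}}}\nc{\cusp}{{\on{cusp}}}\nc{\mon}{{\on{mon}}}
\nc{\Red}{\mathbf{Red}}\nc{\Lev}{\mathbf{Lev}}
\nc{\bind}{\mathbf{ind}}\nc{\bjacq}{\mathbf{jacq}}
\nc{\mmod}{\text{-}\mathbf{mod}}

\begin{document}

\title{Independence of the parabolic at the level of functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the independence of Deligne-Lusztig induction of the parabolic from characters to functors.
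We prove that induction on the DG category of character sheaves is canonically independent of the parabolic,
as conjectured by Gaitsgory, Rozenblyum and Varshavsky, and that its trace of Frobenius is Lusztig induction.
Their functional equation has to be corrected for this, since it is not transitive for $SL_2$.
We also determine for which Levi subgroups the Deligne-Lusztig functor itself is independent of the parabolic.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\ssec{What is the problem?}

Let $G$ be a connected reductive group over an algebraically closed field $k$, and let $M\subset G$ be a Levi subgroup.
Write $\CP(M)$ for the finite set of parabolic subgroups with Levi factor $M$.

\sssec{}

Suppose for a moment that $k=\ol\BF_q$, and that $G$ and $M$ are defined over $\BF_q$, with Frobenius $F$.
Each $P\in\CP(M)$, rational or not, defines a Deligne-Lusztig functor
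$$\DL_P:\Rep(M^F)\to\Rep(G^F)$$
between derived categories of representations, and hence a map $\ch(\DL_P)$ between spaces of class functions.

The main theorem of Gaitsgory, Rozenblyum and Varshavsky \cite[Theorem 8.7.2]{GRV} is that $\ch(\DL_P)$ is the same for all $P$.
Cotner \cite{Co} has since used it to prove the Mackey formula in all the cases left open by \cite{BM}.

\sssec{}

Both results are identities between functions. However, $\ch(\DL_P)$ is the trace of two different functors.
One is $\DL_P$ itself. The other, by \cite[Corollary 8.4.8]{GRV}, is the Grothendieck-Springer functor
$$\Ind_P:\Ch(M)\to\Ch(G)$$
between the DG categories of $\ell$-adic character sheaves. In this paper we study the independence of $P$ for each of the two.

\ssec{Independence for the Grothendieck-Springer functor}

\sssec{}

It is conjectured in \cite[Remark 7.1.3]{GRV} that $\Ind_P$ depends only on the pair $(M,G)$, in a canonical way, so that it is
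acted on by $N_G(M)/M$. For DG categories this means an infinite system of coherences.
We prove a stronger statement, which treats all Levi embeddings at once.

Let $\Red$ be the following $(2,1)$-category. Its objects are connected reductive groups over $k$. Its $1$-morphisms are isomorphisms
onto Levi subgroups. A $2$-morphism $f\Rightarrow f'$ is an element $g$ of the target with $f'=\Ad(g)\circ f$.

\begin{mthm}\label{t:A}
The assignment $G\mapsto\Ch(G)$, with its tautological functoriality in isomorphisms, extends to a functor $\Red\to\DGCat$.
Let $\Ind_{M,G}$ be its value on $M\hookrightarrow G$, and let $\fr_{M,G}$ be the right adjoint of $\Ind_{M,G}$. Then:

\smallskip\noindent{\em(a)} For every $P\in\CP(M)$ there is a canonical isomorphism $\Ind_P\simeq\Ind_{M,G}$.

\smallskip\noindent{\em(b)} For Levi subgroups $L,M\subset G$ there is a canonical isomorphism
$$\fr_{L,G}\circ\Ind_{M,G}\simeq\bigoplus_{w\in L\backslash S/M}\Ind_{L\cap{}^wM,L}\circ\,\fr_{L\cap{}^wM,{}^wM}\circ\Ad(w),$$
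where $S$ is the set of $w\in G$ such that $L\cap{}^wM$ contains a maximal torus of $G$.

\smallskip\noindent{\em(c)} Induction defines an equivalence
$$\bigoplus_M\,\bigl(\Ch(M)^\cusp\bigr)_{N_G(M)/M}\simeq\Ch(G),$$
where $M$ runs over the Levi subgroups up to conjugacy, and $\Ch(M)^\cusp$ is the common kernel of the restriction functors to proper Levi subgroups of $M$.

\smallskip All these data are compatible with automorphisms of $k$, and so with Frobenius.
\end{mthm}

The meaning of ``canonical'' is spelled out in Sect.~\ref{ss:canon}. There is no hypothesis on the characteristic or on the center.

\sssec{}

The next result shows that Theorem \ref{t:A} lies above the results on characters. By \cite[Corollary 8.3.4]{GRV}, the categorical trace of Frobenius
on $\Ch(G)$ is the space of class functions on $G^F$.

\begin{mthm}\label{t:B}
Let $G$ and $M$ be defined over $\BF_q$. The trace of Frobenius on $\Ind_{M,G}$ equals $\ch(\DL_P)$ for every $P\in\CP(M)$.
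\end{mthm}

Thus \cite[Theorem 8.7.2]{GRV} is the trace of Theorem \ref{t:A}(a). In the same way, the Mackey formula is the trace of Theorem \ref{t:A}(b); see Corollary \ref{c:Mackey}.

\ssec{The functional equation needs a correction}

Theorem \ref{t:A}(a) gives a transitive system of isomorphisms $\gamma_{P,Q}:\Ind_P\simeq\Ind_Q$. Another system $i_{P,Q}$, called the functional equation,
is constructed in \cite[Sect. 6.4]{GRV} as the trace of the intertwining functors. The conjecture was formulated with that system in mind.

\begin{mthm}\label{t:C}\hfill

\smallskip\noindent{\em(a)} The isomorphisms $i_{P,Q}$ and $\gamma_{P,Q}$ induce the same maps on the perverse cohomology of $\Ind_P(\CG)$, for every compact $\CG\in\Ch(M)$.

\smallskip\noindent{\em(b)} Let $G=SL_2$, and let $B,B^-$ be opposite Borel subgroups. Then $i_{B^-,B}\circ i_{B,B^-}$ is not homotopic to the identity.
\end{mthm}

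So the conjecture is false for the $i_{P,Q}$ themselves, and becomes true after a correction that is invisible on perverse cohomology.
Point (b) contradicts \cite[Theorems 7.1.2 and 7.1.6]{GRV}; we locate the problem in Remark \ref{r:gap}.
Point (a) repairs the proof of \cite[Theorem 8.7.2]{GRV}, so that theorem and its use in \cite{Co} are unaffected.

\ssec{Independence for the Deligne-Lusztig functor}

\sssec{}\label{sss:angles}

We return to $k=\ol\BF_q$. The functor $\DL_P$ is given by the dual of $R\Gamma_c(Y_P,\Ql)$, where $Y_P$ is the Deligne-Lusztig variety, acted on by $G^F\times M^F$.
Put $d(P)=\dim Y_P$.

Let $\fa=X_*(Z(M)^0)\otimes\BR$. On it $F=q\phi$, with $\phi$ of finite order. For $\theta\in[0,\pi]$, let $\fa_\theta\subset\fa$ be the kernel of $\phi+\phi^{-1}-2\cos\theta$.
Let $\Sigma$ be the set of roots of $G$ that are not roots of $M$, with respect to an $F$-stable maximal torus of $M$. Each $\alpha\in\Sigma$ is a non-zero linear form on $\fa$.
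Let $\theta_\alpha$ and $\theta'_\alpha$ be the smallest and the largest $\theta$ with $\alpha|_{\fa_\theta}\neq0$.

\begin{mthm}\label{t:D}\hfill

\smallskip\noindent{\em(a)} The minimum of $d(P)$ over $\CP(M)$ is $d_{\min}=\frac1{2\pi}\sum_{\alpha\in\Sigma}\theta_\alpha$. If $d(P)=d_{\min}$, the following are equivalent for $Q\in\CP(M)$:
\begin{itemize}
\item[(i)] $d(Q)=d_{\min}$;
\item[(ii)] $R\Gamma_c(Y_P,\BZ_\ell)\simeq R\Gamma_c(Y_Q,\BZ_\ell)$ in $D^b(\BZ_\ell[G^F\times M^F])$;
\item[(iii)] $\DL_P\simeq\DL_Q$.
\end{itemize}
If $M$ lies in no proper $F$-stable parabolic, they are also equivalent to the existence of an equivariant isomorphism between the perfections of $Y_P$ and $Y_Q$.

\smallskip\noindent{\em(b)} The functors $\DL_P$, $P\in\CP(M)$, are all isomorphic if and only if $\theta_\alpha=\theta'_\alpha$ for all $\alpha\in\Sigma$.
For $G$ almost simple, this means that the characteristic polynomial of $\phi$ on $\fa$ is a power of the $e$-th cyclotomic polynomial, with $e\in\{1,2,3,4,6\}$.
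\end{mthm}

Thus every rational Levi subgroup has a distinguished Deligne-Lusztig functor, defined integrally and unique up to isomorphism.

\ssec{What was known before?}

\sssec{}

For \emph{perverse} character sheaves, independence of the parabolic and the Mackey formula go back to Lusztig \cite{Lu2} and Ginzburg \cite{Gi}.
Comparing parabolics over the regular locus is the classical idea; see also \cite{Gu1}. Gunningham \cite{Gu2} showed that both statements fail in the derived category
of all equivariant D-modules on a reductive Lie algebra.

The closest result to Theorem \ref{t:A} is due to P.~Li \cite{Li}. For \emph{complex} groups, he describes the DG category of character sheaves and the induction functors
in combinatorial terms that involve no parabolic. This gives a form of Theorem \ref{t:A} in that setting. His proof glues the group from Lie algebras in the classical topology,
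so it does not reach characteristic $p$ or Frobenius. Our argument is different. It combines Verdier's idea \cite{Ve} of recovering a monodromic sheaf from nearby cycles
with an average over all parabolics.

The comparison of Lusztig induction with induction of character sheaves is due to Lusztig \cite{Lu4} for large $q$. We take it from \cite[Corollary 8.4.8]{GRV}, where it is stated in terms of $i_{P,F^{-1}(P)}$.

\sssec{}

When $M$ is a torus, the equivalences in Theorem \ref{t:D}(a) follow from the theory of minimal length elements \cite{GP,HN}. When $P$ and $Q$ are rational, they are the theorem of
Howlett-Lehrer and Dipper-Du \cite{HL,DD}, which we use. Cyclic shifts of the varieties come from \cite[Theorem 1.6]{DL} and \cite{DM}, and the use of a flow on the chambers from He and Nie \cite{HN}.
A different criterion, for one Lusztig series at a time, is in \cite[Theorem 7.2]{BDR}.

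\sssec{}

We leave two things open. We do not classify the functors $\DL_P$ with $d(P)>d_{\min}$ (see Remark \ref{r:nonmin}). We also do not treat modular coefficients in Theorem \ref{t:A},
whose proof divides by $|\CP(M)|$.

\ssec{Structure of the paper}

Sect.~\ref{s:ext} extends morphisms from the regular locus, and Sect.~\ref{s:can} deduces Theorem \ref{t:A}. Sect.~\ref{s:comp} proves Theorems \ref{t:C}(a) and \ref{t:B}.
Sect.~\ref{s:fail} proves Theorem \ref{t:C}(b). Sect.~\ref{s:DL} proves Theorem \ref{t:D} and can be read on its own.
The higher traces of \cite{GRV} enter only in Sects.~\ref{s:comp} and \ref{s:fail}.

\ssec{Conventions and notation}

We follow the conventions of \cite{GRV} for DG categories and $\Ql$-sheaves, and cite its March 2026 version. For an algebraic group $H$ we write $[H]=H/\Ad(H)$.
Our $\Ch(G)$ and $\Ind_P$ are denoted there by $\Shv^{\ch}(G/\Ad(G))$ and $\on{GrothSpr}^{\ch}_P$. The unipotent radical of $P$ is $N(P)$.
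Constructible complexes are bounded, and the t-structure is the perverse one. A \emph{Kummer sheaf} is a multiplicative local system of rank one on a torus.

\section{Extension from the regular locus}\label{s:ext}

In this section we show that a morphism of character sheaves on $M$, given only over the regular locus, gives rise functorially to a morphism over all of $M$.

\ssec{Recollections}

\sssec{}\label{sss:facts}

For $P\in\CP(M)$, consider $[M]\overset\sfq\leftarrow[P]\overset\sfp\to[G]$ and put $\Ind_P=\sfp_*\sfq^!$, $\fr_P=\sfq_*\sfp^!$. We use three facts.
\begin{itemize}
\item[(i)] These functors preserve character sheaves. The functor $\Ind_P$ is left adjoint to $\fr_P$ and, by Braden's theorem, right adjoint to $\fr_{P^-}$
\cite[Sects. 6.4, 6.6, 7.6]{GRV}. In particular, both preserve compactness.
\item[(ii)] Both are t-exact on constructible complexes \cite{BY}.
\item[(iii)] The category $\Ch(M)$ is generated by objects $\on{CH}(\CK)$ that are compact in $\Shv([M])$. Here $\on{CH}$ is the left adjoint of the Harish-Chandra transform, and $\CK$ is
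equivariant for the Cartan against a Kummer sheaf \cite[Sect. 4.6.7 and Corollary 6.1.12]{GRV}.
\end{itemize}

\sssec{}

Let $f,f':\Phi\to\Phi'$ be natural transformations of continuous functors that send compact objects to constructible complexes. We write
$$f\equiv f'$$
if, on every compact object, $f$ and $f'$ induce the same maps on perverse cohomology.

If $f\equiv f'$ and $f'$ is invertible, then so is $f$. By (i) and (ii), the relation $\equiv$ is preserved by composition with $\Ind_P$ and $\fr_P$ on either side, and hence by adjunction.

\ssec{The regular locus}

\sssec{}

Let $M^\reg\subset M$ be the open subset where $1-\Ad(m)$ is invertible on $\fg/\fm$. Equivalently, $Z_G(m_s)^0\subset M$, where $m_s$ is the semisimple part of $m$. We have an open embedding and an \'etale map
$$j:[M]^\reg\to[M],\qquad \iota:[M]^\reg\to[G].$$
For $m\in M^\reg$, the map $u\mapsto umu^{-1}$ is an isomorphism $N(P)\to mN(P)$. Hence $\sfq$ is an isomorphism over $[M]^\reg$, and we obtain
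$$\tau_P:j^*\circ\fr_P\simeq\iota^!.$$

\sssec{}\label{sss:lambda}

Put $Z=Z(M)^0$. For $R\in\CP(M)$, let $\lambda_R:\Gm\to Z$ be the sum of the coroots of the roots in $N(R)$, and let
$$a_R:\Gm\times[M]\to[M],\qquad(t,m)\mapsto\lambda_R(t)m.$$
The weights of $\lambda_R$ on $\fg/\fm$ are non-zero, and
$$\det\bigl(1-\Ad(\lambda_R(t)m),\fg/\fm\bigr)=\prod_{n\neq0}\det\bigl(1-t^n\Ad(m),\fg_n\bigr).$$
This is a power of $t$ times a regular function on $\BA^1\times M$ that is invertible along $t=0$. Therefore the complement of $a_R^{-1}([M]^\reg)$ in $\Gm\times[M]$ is closed in $\BA^1\times[M]$.
In particular, every $Z$-orbit on $M$ meets $M^\reg$.

\sssec{}

Call a constructible complex on $[M]$ \emph{monodromic} if each simple constituent $A$ of its perverse cohomology satisfies
\begin{equation}\label{e:equiv}
\on{act}^*(A)\simeq\chi\boxtimes A\quad\text{on }Z\times[M]
\end{equation}
for some Kummer sheaf $\chi$.

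\begin{lem}\label{l:mon}
Compact objects of $\Ch(M)$ are monodromic. The functor $j^*$ is fully faithful on monodromic perverse sheaves.
\end{lem}

\begin{proof}
The functor $\on{CH}$ commutes with central translations, so the generators in (iii) satisfy \eqref{e:equiv}. This condition passes to perverse cohomology.
It also passes to subquotients, because the image of the pullback along $Z\times[M]\to[M]$ is closed under subquotients \cite[4.2.6]{BBD}.
Compact objects lie in the thick subcategory spanned by the generators, which proves the first claim.

The constituents of a monodromic perverse sheaf have $Z$-stable support, which must meet $M^\reg$. So the sheaf is the Goresky-MacPherson extension of its restriction.
\end{proof}

\ssec{Nearby cycles}

\sssec{}\label{sss:E}

Let $\Shv(\Gm)^\mon\subset\Shv(\Gm)$ be generated by the Kummer sheaves. Apply the right adjoint of this embedding to $\delta_1$; we get an object $\CE$ with a map $\CE\to\delta_1$.
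By adjunction, for a Kummer sheaf $\chi$,
\begin{equation}\label{e:E1}
C^\cdot(\Gm,\CE\otimes\chi)\overset\sim\to C^\cdot(\Gm,\delta_1\otimes\chi)=\Ql.
\end{equation}
Let $\jmath:\Gm\to\BA^1$ and $i_0:\{0\}\to\BA^1$ be the embeddings. For $\CK\in\Shv(\Gm)^\mon$ we have
\begin{equation}\label{e:E2}
C^\cdot(\Gm,\CK)\overset\sim\to i_0^*\jmath_*\CK,
\end{equation}
as one checks on Kummer sheaves. We keep the notation $\jmath,i_0$ after multiplying by $[M]$, and define
$$\Psi_R:\Shv([M]^\reg)\to\Shv([M]),\qquad\Psi_R(\CF)=i_0^*\jmath_*(\CE\otimes a_R^*j_!\CF).$$

\begin{prop}\label{p:Psi}
There is an isomorphism $\Psi_R\circ j^*\simeq\Id$ on monodromic complexes and on $\Ch(M)$. If $\CF,\CF'$ are monodromic and $f:j^*\CF\to j^*\CF'$, then
$\Psi_R(f):\CF\to\CF'$ agrees with $f$ on perverse cohomology over $[M]^\reg$.
\end{prop}

\begin{proof}
Let $\pr:\Gm\times[M]\to[M]$ be the projection. We have natural transformations of continuous functors
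$$\CF=\pr_*(\delta_1\otimes a_R^*\CF)\leftarrow\pr_*(\CE\otimes a_R^*\CF)\to i_0^*\jmath_*(\CE\otimes a_R^*\CF)\leftarrow\Psi_R(j^*\CF).$$
The last one is always invertible, by Sect.~\ref{sss:lambda}. If $\CF$ satisfies \eqref{e:equiv}, the first two are invertible by \eqref{e:E1}, \eqref{e:E2} and the K\"unneth formula.
They remain invertible under extensions and colimits.

The truncations of $\CF$ and $\CF'$ are monodromic, and $f$ induces maps between their restrictions. Applying $\Psi_R$ to these maps gives
${}^pH^n(\Psi_R(f))=\Psi_R({}^pH^n(f))$. By Lemma \ref{l:mon}, ${}^pH^n(f)=j^*g$ for some $g$, and $\Psi_R(j^*g)=g$.
\end{proof}

\sssec{}

Let $\Phi,\Phi':\Ch(H)\to\Ch(M)$ be continuous functors that preserve compactness. For $f:j^*\Phi\to j^*\Phi'$, put
$$\ol f=\frac1{|\CP(M)|}\sum_{R\in\CP(M)}\Psi_R(f):\Phi\to\Phi'.$$
Proposition \ref{p:Psi} and Lemma \ref{l:mon} give:

\begin{cor}\label{c:bar}
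We have $j^*\ol f\equiv f$. If $f$ is invertible, so is $\ol f$. For $g,g':\Phi\to\Phi'$, the relation $j^*g\equiv j^*g'$ implies $g\equiv g'$.
\end{cor}

\section{The canonical functor}\label{s:can}

In this section we prove Theorem \ref{t:A}. We first construct $\Ind_{M,G}$ for one pair at a time. Coherence in towers of Levi subgroups is then deduced from the Mackey formula.

\ssec{What ``canonical'' means}\label{ss:canon}

\sssec{}

Let $\Red_r$ be the $2$-groupoid of strings of $r$ composable arrows in $\Red$. Concretely, its objects are chains of Levi subgroups $G_0\subset\dots\subset G_r$. Its $1$-morphisms are isomorphisms of chains,
and its $2$-morphisms are conjugations by elements of $G_0$. A construction attached to a chain is \emph{canonical} if it is a functor on $\Red_r$.
The same definition applies to other diagrams in $\Red$, and to chains equipped with a parabolic.

The fiber of $\Red_1\to\Red_0$ over $G$ is an ordinary groupoid $\Lev_G$. Its objects are the Levi subgroups of $G$, and the morphisms $M\to L$ form the finite set $\{w\in G\mid{}^wM=L\}/M$.
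So a canonical functor $\Ch(M)\to\Ch(G)$ is coherently invariant under $N_G(M)/M$.

\sssec{}

The diagram formed by the stacks
$$[G],\quad[M],\quad[M]^\reg,\quad\bigsqcup_{P\in\CP(M)}[P],\quad\bigsqcup_{R\in\CP(M)}\Gm\times[M]\subset\bigsqcup_{R\in\CP(M)}\BA^1\times[M]$$
and the maps of Sect.~\ref{s:ext} is a functor on $\Red_1$. Indeed, an isomorphism of pairs permutes the parabolics and respects $R\mapsto\lambda_R$.
An element of $M$ lies in each $P$ and commutes with each $\lambda_R$, so it defines a $2$-morphism on the whole diagram.

We will apply to such diagrams only the following operations: direct and inverse images, adjunctions, inverses of isomorphisms, finite sums of morphisms, rational scalars, and colimits.
Each makes sense for families of DG categories parameterized by a $2$-groupoid. A morphism of such families is invertible, or has an adjoint, as soon as this holds at every point.
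Hence the results are canonical. The relation $\equiv$ will serve only to check that certain maps are invertible.

\sssec{}

Nothing changes if the morphisms of $\Red$ are allowed to be semilinear over automorphisms of $k$. This gives the compatibility with Frobenius, since the pullbacks along the geometric and the arithmetic Frobenius are mutually inverse.

\ssec{The construction}

\sssec{}

For $P,Q\in\CP(M)$, put $e_{Q,P}=\ol{\tau_Q^{-1}\tau_P}:\fr_P\to\fr_Q$. By Corollary \ref{c:bar}, these are isomorphisms of functors on $\Ch(G)$, and $e_{R,Q}\circ e_{Q,P}\equiv e_{R,P}$.
Let $e$ be the endomorphism of $\bigoplus_P\fr_P$ with matrix $|\CP(M)|^{-1}(e_{Q,P})$. Define
$$\fr_{M,G}=\on{colim}\Bigl(\bigoplus_P\fr_P\overset e\to\bigoplus_P\fr_P\overset e\to\cdots\Bigr).$$
Let $c_P:\fr_P\to\fr_{M,G}$ be the map from the first term.

\begin{prop}\label{p:cP}
Each $c_P$ is an isomorphism, and $c_Q\circ e_{Q,P}\equiv c_P$.
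\end{prop}

\begin{proof}
Evaluate on a compact object $\CF$. The terms of the colimit lie in a fixed range of degrees, and perverse cohomology commutes with filtered colimits.
The maps $e_{Q,P}$ identify all the ${}^pH^n(\fr_P\CF)$ with a single perverse sheaf $A$. Then $e$ acts on $A^{\CP(M)}$ as the averaging projector onto the diagonal.
So the colimit is $A$, and all the $c_P$ induce the same automorphism of $A$, namely division by $|\CP(M)|$.
\end{proof}

\sssec{}

It follows that $\fr_{M,G}$ has a left adjoint $\Ind_{M,G}$, and that $c_P$ induces an isomorphism $\Ind_P\simeq\Ind_{M,G}$. All of this is canonical.
We let $\gamma_{P,Q}:\Ind_P\simeq\Ind_{M,G}\simeq\Ind_Q$ be the composite; it is adjoint to $c_P^{-1}c_Q$.

The maps $\tau_P\circ j^*(c_P^{-1})$ are isomorphisms and are $\equiv$ to one another. So their average is a canonical isomorphism
$$\tau:j^*\fr_{M,G}\simeq\iota^!,\qquad\tau\circ j^*c_P\equiv\tau_P.$$

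\sssec{Transitivity}

Let $H\subset L\subset G$ be Levi subgroups. An element of $H$ is regular for $(H,G)$ exactly when it is regular for $(H,L)$ and for $(L,G)$.
Over this locus, the isomorphisms $\tau$ identify both sides of
\begin{equation}\label{e:trans}
\fr_{H,L}\circ\fr_{L,G}\simeq\fr_{H,G}
\end{equation}
with the pullback from $[G]$. Applying $f\mapsto\ol f$ gives a canonical isomorphism \eqref{e:trans}.

\ssec{The Mackey formula}\label{ss:Mackey}

\sssec{}

Let $L$, $M$ and $S$ be as in Theorem \ref{t:A}(b). For $w\in S$, put $H_w=L\cap{}^wM$ and
$$\Phi_w=\Ind_{H_w,L}\circ\,\fr_{H_w,{}^wM}\circ\Ad(w).$$
Canonicity gives $\Ind_{M,G}\simeq\Ind_{{}^wM,G}\circ\Ad(w)$. The unit of adjunction and \eqref{e:trans} then give
\begin{equation}\label{e:badj}
\fr_{H_w,{}^wM}\circ\Ad(w)\to\fr_{H_w,{}^wM}\circ\fr_{{}^wM,G}\circ\Ind_{M,G}\simeq\fr_{H_w,L}\circ\fr_{L,G}\circ\Ind_{M,G}.
\end{equation}
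Let $b_w:\Phi_w\to\fr_{L,G}\circ\Ind_{M,G}$ be the adjoint map. It is canonical.

\begin{prop}\label{p:Mackey}
The sum of the $b_w$, over $w\in L\backslash S/M$, is an isomorphism.
\end{prop}

We will construct an isomorphism over $[L]^\reg$ geometrically, and then compare it with the $b_w$.

\sssec{}\label{sss:geom}

Fix $Q\in\CP(M)$. Then $Q_w=L\cap{}^wQ$ is a parabolic of $L$ with Levi factor $H_w$. We have
$$[L]^\reg\times_{[G]}[Q]=\{(l,xQ)\in L^\reg\times G/Q\mid l\in{}^xQ\}/L.$$
For such a pair, $l_s$ lies in a maximal torus of ${}^xQ$. This torus is contained in $Z_G(l_s)^0\subset L$, so it contains $Z(L)^0$. Thus $xQ$ lies in
$$(G/Q)^{Z(L)^0}=\bigsqcup_{w\in L\backslash S/M}LwQ/Q,\qquad LwQ/Q\simeq L/Q_w.$$
Up to nilpotents, the fiber product is therefore the \emph{disjoint} union of the stacks $[L]^\reg\times_{[L]}[Q_w]$.

The map from the $w$-th piece to $[{}^wM]$ factors through $[H_w]$. Its image in $H_w$ lies in $L^\reg$, and so is regular for $(H_w,{}^wM)$.
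Base change and the isomorphisms $\tau$ now give
$$(b'_w):\bigoplus_wj^*\Phi_w\simeq\iota^!\Ind_Q\simeq j^*\fr_{L,G}\Ind_{M,G}.$$
By Corollary \ref{c:bar}, the sum of the $\ol{b'_w}$ is an isomorphism.

\sssec{}\label{sss:s}

It remains to show that $b_w\equiv\ol{b'_w}$. Over $[M]^\reg$, the unit $\Id\to\fr_Q\Ind_Q$ is the map
$$s_Q:j^*\to\iota^!\Ind_Q$$
given by direct image along the section $m\mapsto(m,Q/Q)$ of $[M]^\reg\times_{[G]}[Q]$. The same holds for the pairs $({}^wM,G)$ and $(H_w,L)$.

By adjunction and Corollary \ref{c:bar}, it suffices to compare the adjoints of $b_w$ and $\ol{b'_w}$ over the locus of $H_w$ that is regular for $(H_w,G)$. Up to $\equiv$, they are as follows.
The adjoint \eqref{e:badj} of $b_w$ is the direct image along the section $h\mapsto(h,wQ)$.
The adjoint of $\ol{b'_w}$ is the direct image along $h\mapsto(h,Q_w/Q_w)$, followed by the one along $L/Q_w\to G/Q$. These coincide.

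\qed[Proposition \ref{p:Mackey}]

\ssec{Coherence in towers}

\sssec{}

Since $\Ind_{M,G}$ is canonical, it defines a functor
$$\Theta_G:\underset{M\in\Lev_G}{\on{colim}}\,\Ch(M)^\cusp\to\Ch(G),$$
which is canonical in $G$. Its source is the left side of Theorem \ref{t:A}(c).

\begin{prop}\label{p:Theta}
The functor $\Theta_G$ is an equivalence.
\end{prop}

\begin{proof}
Let $\on{ins}_M$ be the functors into the colimit. Since $\Lev_G$ is equivalent to a finite groupoid and the coefficients have characteristic zero, every object of the colimit is a retract of a finite sum of objects $\on{ins}_M(\CG)$.
For cuspidal $\CG'$ on $[L]$ and $\CG$ on $[M]$, we have
$$\CHom(\on{ins}_L\CG',\on{ins}_M\CG)=\bigoplus_{w:M\to L}\CHom(\CG',\Ad(w)\CG).$$
On the other hand, Proposition \ref{p:Mackey} gives
$$\CHom(\Ind_{L,G}\CG',\Ind_{M,G}\CG)=\bigoplus_{w\in L\backslash S/M}\CHom(\CG',\Phi_w\CG).$$
The terms with $H_w\neq{}^wM$ vanish because $\CG$ is cuspidal. The terms with $H_w\neq L$ vanish because $\CG'$ is cuspidal and the left adjoint of induction is also a restriction functor.
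For the remaining $w$, the map $b_w$ is the unit followed by $\Ind_{L,G}\circ\Ad(w)\simeq\Ind_{M,G}$, which is the map induced by $\Theta_G$. So $\Theta_G$ is fully faithful.

Its image is closed under colimits and contains $\Ch(G)^\cusp$. By \eqref{e:trans} and induction on $\dim G$, it contains the image of $\Ind_{L,G}$ for every $L\neq G$.
An object right orthogonal to the image of $\Theta_G$ is therefore cuspidal and orthogonal to itself. Hence it is zero.
\end{proof}

\sssec{Proof of Theorem \ref{t:A}}

Let $\mathbf C:\Red\to\DGCat$ be the left Kan extension of $M\mapsto\Ch(M)^\cusp$ along $\Red_0\to\Red$. By the pointwise formula, $\mathbf C(G)$ is the source of $\Theta_G$.
So $\Theta$ identifies $\mathbf C|_{\Red_0}$ with $G\mapsto\Ch(G)$.

For $L\subset G$, the functor $\mathbf C(L)\to\mathbf C(G)$ is induced by $\Lev_L\to\Lev_G$. Passing to left adjoints in \eqref{e:trans} gives $\Ind_{L,G}\circ\Ind_{H,L}\simeq\Ind_{H,G}$,
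canonically in the chain $H\subset L\subset G$. Take the colimit over $H\in\Lev_L$. We find that $\Theta$ identifies $\mathbf C(L)\to\mathbf C(G)$ with $\Ind_{L,G}$, canonically in $(L,G)$.

Thus $\mathbf C$ is the required functor. Points (a), (b) and (c) are Propositions \ref{p:cP}, \ref{p:Mackey} and \ref{p:Theta}.

\qed[Theorem \ref{t:A}]

\section{Comparison with the functional equation}\label{s:comp}

In this section we compare $\gamma_{P,Q}$ with $i_{P,Q}$, and then take the trace of Frobenius.

\ssec{A rigidity statement}

\sssec{}

By Sect.~\ref{sss:geom}, applied with $L=M$, the section that defines $s_Q$ is open and closed. Restriction to it gives a left inverse $r_Q:\iota^!\Ind_Q\to j^*$ of $s_Q$.
For a natural transformation $\eta:\Ind_P\to\Ind_Q$ of functors on $\Ch(M)$, put
$$\diag(\eta)=r_Q\circ\iota^!(\eta)\circ s_P:j^*\to j^*.$$
Since $\gamma_{P,Q}$ is adjoint to $c_P^{-1}c_Q\equiv e_{P,Q}$, we have $\iota^!(\gamma_{P,Q})\circ s_P\equiv s_Q$. Hence $\diag(\gamma_{P,Q})\equiv\id$.

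\begin{prop}\label{p:rigid}
If $\diag(\eta)\equiv\id$, then $\eta\equiv\gamma_{P,Q}$.
\end{prop}

\begin{proof}
Subtracting $\gamma_{P,Q}$, we assume $\diag(\eta)\equiv0$ and prove $\eta\equiv0$. By adjunction and Sect.~\ref{sss:geom}, $\eta$ amounts to maps $\eta_w:\Id\to\Phi_w$ for $w\in M\backslash S/M$.
We have $j^*\eta_1\equiv\diag(\eta)$, so $\eta_1\equiv0$. We will show that for $w\notin M$, \emph{every} natural transformation $\zeta:\Id\to\Phi_w$ is $\equiv0$.

We may assume that $w$ normalizes a maximal torus of $M$. Let $\lambda=\lambda_P$, and let $\mu:M\to\Gm$ be the sum of the roots in $N(P)$. Put $a=\langle\mu,\lambda\rangle$ and $b=\langle w\mu,\lambda\rangle$.
We claim that $a\neq b$. For a Borel subgroup of $P$ the weight $\mu$ is dominant, so $\mu-w\mu$ is a non-negative combination of simple roots. If $a=b$, only simple roots of $M$ occur.
Then $\mu-w\mu$ is orthogonal to $\mu$, which forces $w\mu=\mu$, and so $w\in M$.

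A monodromic perverse sheaf carries a functorial nilpotent endomorphism $\nu$, the logarithm of the unipotent part of its monodromy along $\lambda$ \cite[Sect. 5]{Ve}.
It is compatible with induction from Levi subgroups of $M$, since $\lambda$ is central. Let $\CJ_n$ be the unipotent local system on $\Gm$ with one Jordan block of size $n$, and let $\sfn$ be the logarithm of its monodromy.

Let $\CG\in\Ch(M)$ be compact, and let $A$ be one of its perverse cohomology sheaves. After choosing parabolics, we regard $\Phi_w$ as a t-exact functor on all constructible complexes.
The objects $\CG\otimes\mu^*\CJ_n$ are compact in $\Ch(M)$, so $\zeta$ induces maps
$$\zeta_n:A\otimes\mu^*\CJ_n\to\Phi_w(A\otimes\mu^*\CJ_n)\simeq\Ind_{Q_w}\bigl(A'\otimes(w\mu)^*\CJ_n\bigr).$$
Here $A'$ is the parabolic restriction of $\Ad(w)A$ to $H_w$, and the isomorphism is the projection formula. The maps $\zeta_n$ commute with $\nu$ and are natural in $\CJ_n$.

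Choose $c$ such that $\nu^c$ kills $A$ and $A'$. Then $(\nu-a\sfn)^c$ kills the source of $\zeta_n$, and $(\nu-b\sfn)^c$ kills its target. As $a\neq b$, we get $\sfn^{2c}\circ\zeta_n=0$.
For $n>2c$, write $\sfn^{n-1}$ as $\CJ_n\twoheadrightarrow\CJ_1\hookrightarrow\CJ_n$. By naturality and exactness, $0=\sfn^{n-1}\circ\zeta_n$ is the composite of a surjection, the map $\zeta_1$, and an injection. So $\zeta_1=0$.
\end{proof}

\ssec{Traces of intertwining functors}

\sssec{}\label{sss:Tr}

We recall the setting of \cite{GRV}. To $G$ one attaches an object $G\mmod$ of a symmetric monoidal $3$-category, whose unit is $\AGCat$.
A stack $Y$ with an action of $G_1\times G_2$ defines a $1$-morphism $t_Y:G_1\mmod\to G_2\mmod$. The scheme $G/N(P)$ defines both $\bind_P$ and its right adjoint $\bjacq_P$.

The trace of the identity is a symmetric monoidal $2$-functor $\Tr$. It is defined on dualizable objects, and on $1$- and $2$-morphisms that are \emph{adjointable}, i.e., have right adjoints \cite[Sect. 1.6.4]{GRV}.
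It takes the adjunction $(\bind_P,\bjacq_P)$ to the usual adjunction $(\Ind_P,\fr_P)$ \cite[Corollary 3.3.11]{GRV}.

The intertwining functor $I_{P,Q}:\bind_P\to\bind_Q$ is pull-push along $G/(N(P)\cap N(Q))$. It becomes invertible on the spectrally finite subcategory of $M\mmod$, whose trace is $\Ch(M)$.
By definition, $i_{P,Q}$ is its trace there \cite[Sects. 5.6, 6.3, 6.4]{GRV}.

\sssec{}\label{sss:open}

Put $\Gamma=G_1\times G_2$. By \cite[Proposition 3.2.5]{GRV} and its proof, $\Tr(t_Y)$ is the composite of the pull-push functors along
$$[G_1]\leftarrow(G_1\times Y)/\Gamma\to(Y\times Y)/\Gamma\leftarrow(G_2\times Y)/\Gamma\to[G_2].$$
They come from the unit and the counit of $t_Y$. By base change, $\Tr(t_Y)$ is pull-push along the inertia stack of $Y/\Gamma$.
This identification is compatible with composition, because the unit and counit of a composite are given by the composite correspondences.

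Let $Y^0\subset Y$ be an invariant open substack, and let $\mathbf o:t_Y\to t_{Y^0}$ be the restriction. Then $\Tr(\mathbf o)$ is obtained by inserting $\mathbf o\otimes(\mathbf o^R)^\vee$ at the middle term, as in \cite[Sect. 7.3]{GRV}.
Since the dual of a direct image is a $!$-pullback, this functor is restriction to $Y^0\times Y^0$. So $\Tr(\mathbf o)$ is restriction to the inertia stack of $Y^0/\Gamma$.

\sssec{Proof of Theorem \ref{t:C}(a)}

First let $Q=P^-$. The $1$-morphism $\bjacq_P\circ\bind_Q$ is given by $N(P)\backslash G/N(Q)$, which contains $M$ as an open substack. Let $\mathbf o$ be the restriction to $M$.
The composite
$$\Id\to\bjacq_P\circ\bind_P\overset{I_{P,Q}}\longrightarrow\bjacq_P\circ\bind_Q$$
is the direct image from this open substack \cite[Sect. 5.8]{GRV}. So its composite with $\mathbf o$ is the identity. Taking traces, we get
$$\Tr(\mathbf o)\circ\fr_P(i_{P,Q})\circ\on{unit}=\id.$$
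By Sect.~\ref{sss:open}, $\Tr(\mathbf o)$ is restriction to the open substack $[M]\subset[P]\times_{[G]}[Q]$. Over $[M]^\reg$ this is $r_Q$. Hence $\diag(i_{P,Q})=\id$.

Next let $P$ and $Q$ be adjacent. They lie in a parabolic $R$ with a Levi factor $L\supset M$, in which $P_L=P\cap L$ and $Q_L=Q\cap L$ are opposite.
We have $G/N(P)=G/N(R)\times^LL/N(P_L)$, and likewise for $Q$ and for the correspondence. Therefore
$$I_{P,Q}=\bind_R(I_{P_L,Q_L}),\qquad i_{P,Q}=\Ind_R(i_{P_L,Q_L}).$$
The maps $s_P$ and $r_Q$ are the composites of those for $R$ and those for $P_L$, $Q_L$. Since $r_Rs_R=\id$, the first case gives $\diag(i_{P,Q})=\id$.
By Proposition \ref{p:rigid}, $i_{P,Q}\equiv\gamma_{P,Q}$.

In general, join $P$ to $Q$ by a minimal gallery. Then $i_{P,Q}$ is the composite of the maps for consecutive pairs \cite[Sect. 7.1.4]{GRV}, and so is $\gamma_{P,Q}$.

\qed[Theorem \ref{t:C}(a)]

\ssec{The trace of Frobenius}

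Now let $G$ and $M$ be defined over $\BF_q$. For a constructible Weil complex $\CA$, let $\sff_\CA$ be the usual function of traces of Frobenius.

\sssec{}\label{sss:span}

By \cite[Sects. 8.3 and 8.5]{GRV}, the class of a compact Weil object $\CG$ in the trace of Frobenius on $\Ch(M)$ is the function $\sff_{\BD\CG}$.

These functions span the space of class functions. Indeed, the functions of the $F$-stable simple character sheaves form a basis, by \cite[Theorem 25.2]{Lu2} and \cite{Lu3}.
Let $A$ be such a sheaf, and let $\varpi:M\to[M]$ be the projection. Then $\varpi_!\varpi^*A$ is compact, and it lies in $\Ch(M)$ because it is a finite extension of shifts of $A$. Its function is $|M^F|\cdot\sff_A$.
Finally, $\BD$ preserves the compact objects of $\Ch(M)$ \cite[Sect. 6.1]{GRV}.

\sssec{Proof of Theorem \ref{t:B}}

Put $P'=F^{-1}(P)$. The isomorphisms of Theorem \ref{t:A}(a) are compatible with Frobenius. So under $\Ind_{M,G}\simeq\Ind_P$, the Frobenius structure on $\Ind_{M,G}$ becomes
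$$\Ind_P\circ F^!\overset{\gamma_{P,P'}}\longrightarrow\Ind_{P'}\circ F^!\simeq F^!\circ\Ind_P.$$
By \cite[Remark 8.4.5 and Corollary 8.4.8]{GRV}, the same composite with $i_{P,P'}$ in place of $\gamma_{P,P'}$ has trace $\ch(\DL_P)$.

For a compact Weil object $\CG$, we obtain two Weil structures on $\Ind_P(\CG)$. By Theorem \ref{t:C}(a) they agree on perverse cohomology, so they have the same function.
The two traces therefore agree on the class of $\CG$, and these classes span.

\qed[Theorem \ref{t:B}]

\begin{cor}\label{c:Mackey}
The trace of Frobenius on $\fr_{M,G}$ is Lusztig restriction. Hence the trace of Frobenius on the isomorphism of Theorem \ref{t:A}(b) is the Mackey formula of \cite{Co}.
\end{cor}

\begin{proof}
Verdier duality commutes with $\Ind_P$ and exchanges $s_P$ with $r_P$. By Proposition \ref{p:rigid}, it takes $\gamma_{P,Q}$ to $\gamma_{Q,P}$ up to $\equiv$.
So Theorem \ref{t:B} also gives $\sff_{\Ind_{M,G}\CG}=\ch(\DL_P)(\sff_\CG)$.

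Put $\langle f,f'\rangle=|G^F|^{-1}\sum_gf(g)f'(g)$. For compact Weil objects $\CA,\CB$, the trace of Frobenius on $\CHom(\CA,\CB)^\vee=C^\cdot_c([G],\CA\otimes\BD\CB)$ is $\langle\sff_\CA,\sff_{\BD\CB}\rangle$, by the trace formula \cite{Su}.
Adjunction now gives
$$\langle\ch(\DL_P)(\sff_\CG),\sff_{\BD\CF}\rangle=\langle\sff_\CG,\sff_{\BD\fr_{M,G}\CF}\rangle.$$
So the trace of $\fr_{M,G}$ is the transpose of $\ch(\DL_P)$. This is Lusztig restriction, since the character of $H^*_c(Y_P)$ is integer-valued and hence invariant under inversion.

In Theorem \ref{t:A}(b), only the $F$-stable double cosets contribute to the trace. By Lang's theorem for the connected groups $L\times M$ and $H_w$, they are indexed by $L^F\backslash S^F/M^F$.
\end{proof}

\section{Failure of transitivity}\label{s:fail}

In this section we prove Theorem \ref{t:C}(b). We put $I_{B,B^-}$ and $I_{B^-,B}^{-1}$ into an exact triangle whose third term is induced from the torus, and we show that this term has non-zero trace.

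Let $G=SL_2$ and $T=\Gm$. We work throughout with the spectrally finite subcategories. For $T$, this is the category $T\mmod^\mon$ of monodromic modules.

\ssec{Additivity of the trace}

\begin{lem}\label{l:add}
Let $t,t'$ be adjointable $1$-morphisms between dualizable objects, and let $\delta_1\to\delta_2\to\delta_3$ be an exact triangle of adjointable $2$-morphisms $t\to t'$.
Then $\Tr(\delta_2)=\Tr(\delta_1)+\Tr(\delta_3)$.
\end{lem}

\begin{proof}
Let $\mathbf A$ be the DG category freely generated by an arrow $a_1\to a_2$, and let $a_3$ be its cone. The map $\delta_1\to\delta_2$ defines a $2$-morphism $\delta:\mathbf A\otimes t\to t'$, with $\delta_i=\delta\circ(a_i\otimes\id)$.
It is adjointable, with right adjoint given by the arrow $\delta_2^R\to\delta_1^R$. Since $\Tr$ is a monoidal $2$-functor,
$$\Tr(\delta_i)=\Tr(\delta)\circ(\on{cl}(a_i)\otimes\id),$$
where $\on{cl}(a_i)$ is the class of $a_i$ in the Hochschild homology of $\mathbf A$. These classes satisfy $\on{cl}(a_2)=\on{cl}(a_1)+\on{cl}(a_3)$.
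\end{proof}

In particular, a shift by $2$ does not change the trace.

\ssec{An exact triangle}

\sssec{}

Let $\mathbf s$ be the automorphism of $T\mmod^\mon$ induced by the inversion $s$ of $T$. It is given by $T_s$, a copy of $T$ with one of the two actions twisted by $s$.
Let $\mathbf E$ be the endomorphism given by the point. Direct image along $T\to\on{pt}$ and $!$-pullback along $T_s\to\on{pt}$ define
$$\Id\overset{\mathbf u}\longrightarrow\mathbf E\overset{\mathbf v}\longrightarrow\mathbf s.$$
The underlying functors $\Shv(T)^\mon\to\Vect\to\Shv(T_s)^\mon$ preserve compactness. So $\mathbf u$ and $\mathbf v$ are adjointable \cite[Lemma 2.2.13]{GRV}.

\sssec{}

Put $X=\BA^2\setminus\{0\}$. The two columns of a matrix identify $G/N(B)$ and $G/N(B^-)$ with $X$, and $G$ with $\{(x,y)\mid\det(x,y)=1\}$.
The torus acts by $x\mapsto tx$ and $y\mapsto t^{-1}y$. In particular, $\bind_{B^-}=\bind_B\circ\mathbf s$.

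The map $\det:X\times X\to\BA^1$ is invariant under $G\times T$. So each $\CK\in\Shv(\BA^1)$ defines a $2$-morphism
$$\Rad_\CK:\bind_B\to\bind_{B^-},\qquad\CF\mapsto(\pr_2)_*\bigl(\pr_1^!\CF\overset!\otimes{\det}^!\CK\bigr),$$
and $\Rad_{\delta_1}=I_{B,B^-}$. The following is a form of the standard rank one computation with monodromic kernels.

\begin{prop}\label{p:triangle}
There is an exact triangle $I_{B^-,B}^{-1}[2]\to I_{B,B^-}\to\bind_B(\mathbf v\circ\mathbf u)$.
\end{prop}

\begin{proof}
By \eqref{e:E1} and \eqref{e:E2}, we have an exact triangle $\jmath_!\CE\to\jmath_*\CE\to\delta_0$ on $\BA^1$, and $C^\cdot(\BA^1,\jmath_!\CE)=0$. We apply $\Rad$ to it.

The locus $\det\neq0$ is $\Gm\times G$. So $\Rad_{\jmath_*\CE}$ is $I_{B,B^-}$ composed with the action of $\CE\in\Shv(T)$. The latter is the identity on monodromic modules.

The locus $\det=0$ is $X\times_{\BP^1}X$. So $\Rad_{\delta_0}$ is direct image to $\BP^1$ followed by $!$-pullback. This is $\bind_B(\mathbf v\circ\mathbf u)$.

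The kernel of $I_{B^-,B}\circ\Rad_{\jmath_!\CE}$ is the direct image to $\{(x,x')\}$ of the $!$-pullback of $\jmath_!\CE$ under the function $\det(x,y)$ on
$\{(x,y,x')\mid\det(x',y)=1\}$. Where $x$ and $x'$ are independent, this function identifies the fibers with $\BA^1$, and the kernel vanishes.
On the closed locus $x=ax'$, the function equals $a$ and the fibers are affine lines, so the kernel is $a^!\CE[2]$. Thus the composite is the action of $\CE[2]$, i.e., the shift by $2$.
\end{proof}

\sssec{}

Put $u=\Tr(\mathbf u)$ and $v=\Tr(\mathbf v)$. Lemma \ref{l:add} gives
\begin{equation}\label{e:defect}
i_{B,B^-}-i_{B^-,B}^{-1}=\Ind_B(v\circ u).
\end{equation}
By Proposition \ref{p:Mackey}, the identity is a direct summand of $\fr_B\circ\Ind_B$. So $\Ind_B$ is faithful on homotopy categories, and it remains to find an object on which $v\circ u\neq0$.

\ssec{The computation on the torus}

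\begin{lem}\label{l:nonzero}
Both $u$ and $v$ are non-zero.
\end{lem}

\begin{proof}
Precompose with the adjointable $1$-morphism $\AGCat\to T\mmod^\mon$ given by the regular module $\Shv(T)^\mon$.

If we then take invariants, $\mathbf u$ becomes the direct image $\Vect\to\Shv(\on{pt}/T)$. It has an adjointable left inverse, the renormalized cohomology $C^\cdot_\blacktriangle(\on{pt}/T,-)$.
If instead we forget the action, $\mathbf v$ becomes the $!$-pullback $\Vect\to\Shv(T)^\mon$. It has an adjointable left inverse, the $!$-fiber at $1$.

So both functors have non-zero trace. These traces are obtained from $u$ and $v$ by composing with functors on both sides.
\end{proof}

\sssec{}

By Sect.~\ref{sss:open}, $\Tr(\mathbf s)=s^*$, and $E=\Tr(\mathbf E)$ is the functor $\CG\mapsto C^\cdot_\blacktriangle([T],\CG)\otimes\omega_{[T]}$.
It factors on both sides through the direct summand of $\Ch(T)$ with unipotent monodromy. We restrict to this summand.

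Since $[T]=T\times\on{pt}/T$, the summand is compactly generated by $\CG_0=\varpi_*\Ql$, for $\varpi:T\to[T]$. The algebra of endomorphisms of $\CG_0$ is
$$\sA=C^\cdot(T)\otimes C_\cdot(T)=\Lambda[\xi,\epsilon],\qquad\deg\xi=1,\quad\deg\epsilon=-1,$$
and $s$ acts by $-1$ on both generators. Continuous endofunctors are thus modules over the exterior algebra $\sB=\Lambda[\xi',\xi'',\epsilon',\epsilon'']$. The functors $\Id$, $E$ and $s^*$ correspond to
$$\sA=\sB/(\xi'-\xi'',\epsilon'-\epsilon''),\qquad E=\sB/(\epsilon',\epsilon'')[1],\qquad\sA_s=\sB/(\xi'+\xi'',\epsilon'+\epsilon'').$$
For $E$, this follows from the K\"unneth formula and from $C^\cdot([T],\CG_0)=\Lambda[\xi]$ and $\CHom(\CG_0,\omega_{[T]})=\Lambda[\xi][1]$.

\sssec{}

Put $\sB_0=\Lambda[\epsilon',\epsilon'']$. The module $E$ is induced from the $\sB_0$-module $\Ql[1]$. Since exterior algebras are self-dual up to shift, it is also coinduced from $\Ql[-1]$.
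Therefore, as graded vector spaces,
\begin{align*}
\Ext^\bullet_\sB(\sA,E)&=\Ext^\bullet_{\sB_0}(\sA,\Ql[-1])\simeq\Lambda[\xi]\otimes\Ql[z],\\
\Ext^\bullet_\sB(E,\sA_s)&=\Ext^\bullet_{\sB_0}(\Ql[1],\sA_s)\simeq\Lambda[\xi]\otimes\Ql[z],
\end{align*}
with $\deg z=2$. Both are one-dimensional in degree $0$. They are spanned there by the maps $1\mapsto\xi'-\xi''$ and $1\mapsto\epsilon'$, respectively, as these maps are non-zero on cohomology.

By Lemma \ref{l:nonzero}, $u$ and $v$ are non-zero multiples of these two maps. So $v\circ u$ sends $1\in\sA$ to a non-zero multiple of
$$(\xi'-\xi'')\epsilon'=2\xi'\epsilon'\neq0\quad\text{in }\sA_s.$$
Thus $v\circ u$ is non-zero on $\CG_0$. By \eqref{e:defect}, $i_{B^-,B}\circ i_{B,B^-}$ differs from the identity on $\Ind_B(\CG_0)$.

\qed[Theorem \ref{t:C}(b)]

\begin{rem}\label{r:gap}
The argument of \cite[Sect. 7.4]{GRV} rests on \cite[Lemma 6.4.6]{GRV}. That lemma asserts, without a written proof, that $i_{P,Q}$ commutes with inversion on $G$.
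Inversion acts on traces through the operation $t\mapsto(t^R)^\vee$, which takes $I_{P,Q}$ to $I_{Q,P}^{-1}$ rather than to itself. None of the results of \cite{GRV} that we have quoted depends on that lemma.
\end{rem}

\section{The Deligne-Lusztig functor}\label{s:DL}

In this section we prove Theorem \ref{t:D}. We keep the notation of Sect.~\ref{sss:angles}.

\ssec{Crossing a wall}

\sssec{}

For $x\in G/N(P)$ and $y\in G/N(Q)$, write $x\sim y$ if both are represented by the same element of $G$. Then
$$Y_P=\{x\in G/N(P)\mid x\sim F(x)\}.$$
This variety is smooth of pure dimension $d(P)=\dim N(P)/(N(P)\cap N(FP))$. The map $F:Y_P\to Y_{FP}$ is an isomorphism on perfections.
(The variety used in \cite[Sect. 3.4]{GRV} is $Y_{F^{-1}P}$, which therefore defines the same functor.) Write $P\approx Q$ if the perfections of $Y_P$ and $Y_Q$ are $G^F\times M^F$-equivariantly isomorphic.

\sssec{}

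The kernels in $\fa$ of the roots in $\Sigma$ are the \emph{walls}. We identify the chambers with $\CP(M)$, so that $F$ acts on them as $\phi$. Let $\mathsf W(P)$ be the set of walls that separate $P$ from $FP$.
Then $d(P)=\sum_{H\in\mathsf W(P)}m_H$, where $2m_H$ is the number of roots with kernel $H$. Note that $m_{\phi H}=m_H$. Call a wall \emph{split} if $\phi$ preserves it and each of its two sides.

We say that $Q$ is \emph{between} $P$ and $R$ if $N(P)\cap N(R)\subset N(Q)$. In that case $N(Q)=(N(Q)\cap N(P))\cdot(N(Q)\cap N(R))$. It follows that the projection
\begin{equation}\label{e:between}
\{x\sim z\sim y\}\to\{x\sim y\},\qquad x\in G/N(P),\ z\in G/N(Q),\ y\in G/N(R),
\end{equation}
is defined and is an isomorphism, since both sides are $G/(N(P)\cap N(R))$.

\begin{lem}\label{l:wall}
Let $P$ and $Q$ be adjacent along a wall $H$ that is not split.

\noindent{\em(a)} If $H\in\mathsf W(P)$, then $d(Q)\le d(P)$.

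\noindent{\em(b)} If $d(Q)=d(P)$, then $P\approx Q$.
\end{lem}

\begin{proof}
The set $\mathsf W(Q)$ is the symmetric difference of $\mathsf W(P)$, $\{H\}$ and $\{\phi H\}$. This gives (a).

For (b), we claim that $H\in\mathsf W(P)$ and $\phi H\in\mathsf W(Q)$, after possibly exchanging $P$ and $Q$. If $\phi H=H$, then $\phi$ swaps the two sides of $H$, and the claim is clear.
Otherwise exactly one of the two sets contains $H$, say $\mathsf W(P)$. The equality $d(P)=d(Q)$ then forces $\phi H\in\mathsf W(Q)$.

So in the sequence $P,Q,FP,FQ,F^2P,\dots$, each inner term is between its neighbors. For $x\in Y_P$, let $\sigma(x)\in G/N(Q)$ be the unique point $z$ with $x\sim z\sim F(x)$.
Since $z\sim F(x)\sim F(z)$, \eqref{e:between} shows that $z\in Y_Q$. Repeating the construction gives equivariant maps
$$Y_P\overset\sigma\to Y_Q\to Y_{FP}\to Y_{FQ},$$
in which the composite of two consecutive arrows is $F$. So all three are isomorphisms on perfections.
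\end{proof}

\ssec{A flow on the chambers}

\sssec{}

For $v\in\fa$, put $v(t)=\exp(t\phi)v$. Call $v$ \emph{regular} if it lies on no wall, and write $d(v)$ for the value of $d$ on its chamber.
Call a regular $v$ \emph{generic} if its trajectory meets no intersection of two distinct walls. Almost every $v$ is generic.

\begin{lem}\label{l:flow}
Let $v$ be generic. Its trajectory crosses only non-split walls, and $d(v(t))$ is non-increasing.
\end{lem}

\begin{proof}
Suppose that $v(t_0)\in H=\ker\alpha$. A $\phi$-stable wall is preserved by the flow, so $\phi H\neq H$. By genericity $v(t_0)\notin\phi^{-1}H$, that is, $\alpha(\phi v(t_0))\neq0$.
This number is the derivative of $\alpha(v(t))$ at $t_0$. So just before $t_0$, the numbers $\alpha(v(t))$ and $\alpha(\phi v(t))$ have opposite signs. Now apply Lemma \ref{l:wall}(a).
\end{proof}

\sssec{}

Let $v_\theta$ be the component of $v$ in $\fa_\theta$. Let $\Omega\subset\fa$ be the set of $v$ such that
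$$\bigl(\alpha(v_{\theta_\alpha}),\alpha(\phi v_{\theta_\alpha})\bigr)\neq(0,0)\quad\text{for all }\alpha\in\Sigma\text{ with }\theta_\alpha<\pi.$$
Each condition removes a linear subspace. Its codimension is $1$ if $\theta_\alpha=0$, and $2$ otherwise. In this subsection, $d_{\min}$ stands for the number $\frac1{2\pi}\sum_\alpha\theta_\alpha$.

\begin{lem}\label{l:limit}
Let $K\subset\Omega$ be compact. For all sufficiently large $t$, every regular point of $\exp(t\phi)K$ has $d=d_{\min}$.
\end{lem}

\begin{proof}
Let $n$ be the order of $\phi$, and let $v\in K$ be such that $v(t)$ is regular. Since $d$ is $\phi$-invariant, $2n\cdot d(v(t))$ is the sum over $\alpha\in\Sigma$ of the number of sign changes in the cyclic sequence
$$\alpha(\phi^iv(t)),\qquad i\in\BZ/n.$$
We show that this number is $n\theta/\pi$, where $\theta=\theta_\alpha$. If $\theta=\pi$, then $\alpha\circ\phi=-\alpha$ and the sequence alternates.

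Let $\theta<\pi$. On $\fa_\vartheta$, the operator $\exp(t\phi)$ is $e^{t\cos\vartheta}$ times a rotation, so the component $v_\theta$ dominates.
After a positive rescaling, the sequence is $\cos(i\theta+c)+o(1)$. Here $c$ depends on $v$ and $t$, and the error tends to $0$ uniformly on $K$.

If $\theta=0$, then $c\in\{0,\pi\}$ and there is no sign change. If $\theta>0$ and a term $\cos(i\theta+c)$ is close to $0$, its two neighbors are close to $\sin\theta$ and $-\sin\theta$.
So the sign of such a term does not affect the count. The count is therefore the number of zeros of the cosine in a half-open interval of length $n\theta\in2\pi\BZ$, which is $n\theta/\pi$.
\end{proof}

\begin{cor}\label{c:minmax}
The minimum of $d$ is $\frac1{2\pi}\sum_\alpha\theta_\alpha$, and its maximum is $\frac1{2\pi}\sum_\alpha\theta'_\alpha$.
\end{cor}

\begin{proof}
Every chamber contains a generic point of $\Omega$, so the first claim follows from Lemmas \ref{l:flow} and \ref{l:limit}.
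Their proofs use only that $\phi$ has finite order and permutes the family of linear forms $\Sigma$. So they apply to $-\phi$. This replaces $d$ by $|\Sigma|/2-d$, and $\theta_\alpha$ by $\pi-\theta'_\alpha$.
\end{proof}

\ssec{Proof of Theorem \ref{t:D}}

\sssec{}\label{sss:easy}

Clearly (ii) implies (iii). The dimension $d(P)$ can be read off from $\DL_P$: its value on the regular representation is the dual of $R\Gamma_c(Y_P,\Ql)$, whose lowest cohomology is in degree $-2d(P)$.
So (iii) implies (i).

Assume now that $d(P)=d(Q)=d_{\min}$. Choose generic points $v,v'\in\Omega$ in these two chambers. By Lemma \ref{l:flow}, $d$ is constant along their trajectories for $t\geq0$.
By Lemma \ref{l:wall}(b), the chambers met by the first are $\approx P$, and those met by the second are $\approx Q$.

\sssec{The elliptic case}

Suppose that $M$ lies in no proper $F$-stable parabolic. This means that all roots vanish on $\fa_0$, i.e., $\theta_\alpha>0$ for all $\alpha\in\Sigma$. Then no wall is split, and $\Omega$ is connected.

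Choose a connected open set $U$ that contains $v$ and $v'$ and has compact closure in $\Omega$. Take $t$ large, with $v(t)$ and $v'(t)$ regular.
Inside $\exp(t\phi)U$, join $v(t)$ to $v'(t)$ by a polygonal path that crosses the walls one at a time. By Lemma \ref{l:limit}, all the chambers on this path have $d=d_{\min}$.
By Lemma \ref{l:wall}(b), $P\approx Q$. This implies (ii).

\sssec{The general case}

Let $L\supset M$ be the $F$-stable Levi subgroup whose roots are those that vanish on $\fa_0$. The pair $(M,L)$ is elliptic. The roots outside $L$ have $\theta_\alpha=0$, so $d_{\min}$ is the same for $L$ as for $G$.

For such a root and large $t$, the sign of $\alpha(v(t))$ is that of $\alpha(v_0)\neq0$. So the chamber $P_1\approx P$ of $v(t)$ is contained in the parabolic $R$ defined by $v_0\in\fa_0$.
This parabolic is $F$-stable, with Levi factor $L$. By transitivity \cite[Lemma 3]{Lu1},
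$$Y_{P_1}\simeq G^F/N(R)^F\times^{L^F}Y_{P_1\cap L}.$$
Hence
$$R\Gamma_c(Y_P,\BZ_\ell)\simeq\BZ_\ell[G^F/N(R)^F]\underset{\BZ_\ell[L^F]}\otimes R\Gamma_c(Y_{P_1\cap L},\BZ_\ell),$$
and $Y_{P_1\cap L}$ has dimension $d_{\min}$. There is a similar formula for $Q$, with the same $L$.

The second factors in the two formulas are isomorphic, by the elliptic case. So are the first factors: over any ring in which $q$ is invertible, the permutation bimodule on $G^F/N(R)^F$
is independent of the $F$-stable parabolic $R\in\CP(L)$, up to isomorphism \cite{HL,DD}. This proves (ii), and completes point (a).

\sssec{}

By point (a) and Sect.~\ref{sss:easy}, the $\DL_P$ are all isomorphic if and only if $d$ is constant. By Corollary \ref{c:minmax}, this means that $\theta_\alpha=\theta'_\alpha$ for all $\alpha$.
Equivalently, each $\alpha|_\fa$ is an eigenvector of $\phi+\phi^{-1}$.

Let $G$ be almost simple, and choose a Borel subgroup in some $P\in\CP(M)$. The simple roots outside $M$ restrict to a basis of $\fa^*$. The highest root restricts to a combination of this basis with all coefficients positive.
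If all of these are eigenvectors, then $\phi+\phi^{-1}$ is a scalar; the converse is clear. Since $\phi$ is rational and of finite order, $\phi+\phi^{-1}$ is a scalar exactly when all its eigenvalues are primitive $e$-th roots of unity for a single $e\in\{1,2,3,4,6\}$,
where ``its'' refers to $\phi$.

\qed[Theorem \ref{t:D}]

\begin{rem}\label{r:nonmin}
Above the minimum, $d(P)$ does not determine $\DL_P$. In the Weyl group of $GL_5$, the permutations $(13)(45)$ and $(13)(24)$ are conjugate, and both have length $4$.
The irreducible components of the corresponding varieties in the flag variety are indexed by the $\BF_q$-points of the Grassmannians of $3$-planes and of $4$-planes, respectively.
So the two functors already differ on the trivial character.
\end{rem}

\end{document}
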